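\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
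\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\RR}{\mathsf{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Pres}{Pres}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Eq}{Eq}

\begin{document}

\title{The smooth local structure of algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an algebraic stack with affine diagonal, locally of finite type over a field of characteristic zero, is smooth-locally around every rational point the quotient of an affine scheme by the stabilizer of that point. The stabilizer is arbitrary. The same holds in every characteristic for smooth stacks and their substacks. This removes linear reductivity from the local structure theorem of Alper, Hall and Rydh, at the unavoidable cost of replacing \'etale charts by smooth ones. The result is a special case of a factorization theorem for morphisms from quotient stacks. As applications, we obtain versal deformations that are equivariant for the full automorphism group, a form of Sumihiro's theorem for all affine groups, atlases that lift all residual gerbes, and a proof of the \'etale slice theorem that uses neither Tannaka duality nor Artin approximation.
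\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

This paper establishes a local structure theorem for algebraic stacks at points with arbitrary stabilizer (Theorem~\ref{T:local}). Extending Luna's slice theorem \cite{luna}, Alper, Hall and Rydh showed that a stack is \'etale-locally a quotient of an affine scheme near any point whose stabilizer is linearly reductive \cite{ahr1,ahr2}. That hypothesis excludes many points of interest. Automorphism groups of unstable objects usually have a unipotent radical, and in positive characteristic even $\GL_2$ is not linearly reductive. For general stabilizers the \'etale statement is false (Appendix~\ref{A:examples}). We show that it becomes true in the smooth topology, with the chart still affine and the group still exactly the stabilizer.

Each step of the method of \cite{ahr1,ahr2} before algebraization takes place in the formal neighborhood of the point, where linear reductivity makes the obstructions vanish. Our method is different and uses no formal geometry. It gives a global result (Theorem~\ref{T:factor}), in which the point is replaced by any morphism from a stack with the resolution property.

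\subsection{A local structure theorem}
We work over a noetherian ring $k$ of finite Krull dimension. In positive and mixed characteristic, we use the following condition on an algebraic stack $\cX$.
\begin{itemize}
\item[(R)] There is a quasi-affine morphism from $\cX$ to a regular algebraic stack that is of finite type over $k$ and has affine diagonal.
\end{itemize}
It holds for regular stacks of finite type with affine diagonal and for their locally closed substacks. Over a field, it also holds for all quotients of quasi-affine schemes of finite type by $\GL_n$.

\begin{theorem}[Local structure]\label{T:local}
Let $\cX$ be an algebraic stack with affine diagonal, locally of finite type over a field $k$. Let $x\in\cX(k)$ be a point with stabilizer group scheme $G_x$. If $k$ has positive characteristic, assume that some open neighborhood of $x$ satisfies \textup{(R)} or that $G_x$ is linearly reductive. Then there exist an affine scheme $\Spec A$ of finite type with an action of $G_x$, a fixed $k$-point $w$, and a smooth representable morphism
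\[
h\colon \bigl([\Spec A/G_x],w\bigr)\longrightarrow(\cX,x)
\]
that induces the identity of $G_x$ on stabilizers. The composition $\Spec A\to\cX$ is smooth as well.
\end{theorem}

In characteristic zero, the theorem applies for instance to every rational point of the stack of coherent sheaves on a proper algebraic space, and of the stack of complexes without negative self-extensions on a smooth projective variety.

\begin{remark}[Known results]
For linearly reductive $G_x$, the theorem holds with $h$ \'etale, and affine stabilizers suffice in place of affine diagonal \cite{ahr1,ahr2}. At other points, these papers give smooth charts $[\Spec A/H]$ for linearly reductive subgroups $H\subseteq G_x$ with $G_x/H$ smooth. Such charts lose the unipotent radical of $G_x$. The extension to closed substacks in \cite{ahhlr} likewise requires linear reductivity. Atlases by schemes that lift all field-valued points are constructed in \cite[\S6]{lmb}, \cite{aizenbud-avni} and \cite{deshmukh-hall}; they lift no automorphisms. If $\cX=[X/G]$ is a global quotient and $x$ comes from $X(k)$, then $[X/G_x]\to\cX$ is a chart with the right stabilizer, but it need not be affine near $x$.
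\end{remark}

\begin{remark}[The hypotheses]
One cannot make $h$ \'etale, even for $\cX=[\bP^1/\Ga]$. We do not remove condition (R) in positive characteristic. It enters only through Lemma~\ref{L:lift} and a colimit argument in Proposition~\ref{P:representable}. We also do not treat stacks whose diagonal is not affine, nor the conjecture that \'etale quotient charts exist at reductive points in positive characteristic \cite{alper-hl}.
\end{remark}

\subsection{Smooth factorizations}
An algebraic stack of finite type over $k$ is \emph{basic} if it admits a quasi-affine morphism to $B\GL_{n,k}$ for some $n$. For stacks with affine diagonal, this is equivalent to the resolution property \cite{totaro,gross}. The classifying stack of an affine group scheme of finite type over a field is basic and smooth.

\begin{theorem}[Smooth factorization]\label{T:factor}
Let $\cX$ be an algebraic stack of finite type over $k$ with affine diagonal. Let $\cB$ be a basic stack, let $\cZ\to\cB$ be an affine morphism of finite type, and let $z\colon\cZ\to\cX$ be any $k$-morphism. Assume that either
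\begin{enumerate}
\item[(a)] $\cB$ has finite cohomological dimension (automatic if $\bQ\subseteq k$); or
\item[(b)] $\cX$ satisfies \textup{(R)}.
\end{enumerate}
Then $\cZ\to\cX\times\cB$ factors as
\[
\cZ\hookrightarrow\cW\longrightarrow\cX\times\cB,
\]
where the first morphism is a closed immersion, the second is smooth, and $\cW$ is affine over $\cB$. If $z$ is quasi-affine, then we can arrange that $\cW\to\cX$ is representable.
\end{theorem}

When $\cB$ is smooth over $k$, the morphism $\cW\to\cX$ is smooth. Theorem~\ref{T:local} is the case $\cZ=\cB=BG_x$.

To prove Theorem~\ref{T:factor}, we fix an atlas $U\to\cX$ by an affine scheme and proceed as follows.
\begin{enumerate}
\item We consider a functor $\Phi$ that parameterizes presentations of the fibers of $U\to\cX$ by generators and equations of bounded degree. It is formally smooth over $\cX\times\cB$ and receives a morphism from $\cZ$, but it is not an algebraic stack in general.
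\item We show that the functions on $\Phi$ determine the underlying point of $\cX$. This gives a morphism $\alpha\colon\Phi\to\cT$ over $\cX\times\cB$, where $\cT$ is quasi-affine over $\cB$. The stack $\cT$ need not be flat over $\cX$.
\item Since $\cT$ has enough vector bundles, the base change $\cT\times\Phi$ has a formally smooth cover by an algebraic stack $\widetilde\cT$ to which $\cZ$ lifts.
\item We pull $\widetilde\cT$ back along the graph of $\alpha$. The result is a closed substack of $\widetilde\cT$, hence algebraic, and it is formally smooth over $\Phi$, hence over $\cX\times\cB$.
\end{enumerate}

\subsection{Applications}

\subsubsection{Equivariant deformation theory}
Rim proved that the action of a linearly reductive group of automorphisms extends to a formal miniversal deformation \cite{rim}. For non-reductive groups this fails \cite{doan}. Once minimality is dropped, the action of the whole automorphism group extends, and it does so algebraically.

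\begin{corollary}[Equivariant versal deformations]\label{C:rim}
In the situation of Theorem~\ref{T:local}, the object $x$ has a versal deformation over a pointed affine scheme $(\Spec A,w)$ of finite type to which the action of $G_x$ extends. The base is the zero scheme of a $G_x$-equivariant polynomial map between finite-dimensional representations, and $w$ is the origin.
\end{corollary}

\subsubsection{Equivariant geometry}
Torus actions on normal varieties have invariant affine open covers \cite{sumihiro}. Fixed points of linearly reductive groups have equivariant affine \'etale neighborhoods \cite{ahr1}. In the smooth topology, no condition on the group is needed.

\begin{corollary}[Sumihiro's theorem for all affine groups]\label{C:sumihiro}
Let $G$ be an affine group scheme of finite type over a field $k$, acting on an algebraic space $X$ of finite type with affine diagonal. Assume that $k$ has characteristic zero or that $X$ is regular. Then every equivariant morphism $Z\to X$ from an affine $G$-scheme of finite type factors equivariantly through a smooth morphism $\Spec A\to X$ from an affine $G$-scheme. In particular, every fixed $k$-point of $X$ is the image of a fixed $k$-point under such a morphism.
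\end{corollary}

\subsubsection{Atlases that lift all residual gerbes}
A single chart can be made to serve all points, closed or not.

\begin{corollary}\label{C:atlas}
Let $\cX$ be an algebraic stack of finite type over $k$ with affine diagonal. Assume that $\bQ\subseteq k$ or that $\cX$ satisfies \textup{(R)}. Then there is a smooth representable morphism $h\colon\cW\to\cX$ from a basic stack such that every $x\in|\cX|$ has a preimage $w$ at which $h$ induces an isomorphism of residual gerbes.
\end{corollary}

\subsubsection{The \'etale slice theorem}
If $G_x$ is linearly reductive, then a smooth chart can be cut down equivariantly to an \'etale one. This gives a new proof of the main theorem of \cite{ahr1} for stacks with affine diagonal (Corollary~\ref{C:etale}).

\subsection{Overview}
Section~\ref{S:basic} contains the results on vector bundles that we need. Section~\ref{S:pres} carries out step (2), and Section~\ref{S:derived} steps (1) and (3). The two theorems are proved in Section~\ref{S:main} and the applications in Section~\ref{S:applications}.

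\subsection{Conventions and recollections}\label{SS:conventions}
From now on, a \emph{stack} is an algebraic stack of finite type over $k$ with affine diagonal. We write \emph{algebraic stack} when no finiteness is intended. For a vector bundle $P$, we let $\Tot(P)=\Spec\Sym P^\vee$. Pullbacks are indicated by subscripts, which we often omit for vector bundles. Complexes are indexed cohomologically, and \emph{connective} means that the cohomology sheaves $\cH^i$ vanish for $i>0$. We use the following facts about a stack $\cT$.
\begin{enumerate}
\item[(F1)] Every quasi-coherent sheaf on $\cT$ is the union of its coherent subsheaves \cite[Prop.~15.4]{lmb}.
\item[(F2)] If $\cT$ is quasi-affine over a basic stack $\cB$, then every coherent sheaf on $\cT$ is a quotient of the pullback of a vector bundle on $\cB$ \cite{totaro,gross}.
\item[(F3)] The functor $\D^+(\mathrm{QCoh}(\cT))\to\D^+_{\mathrm{qc}}(\cT)$ is an equivalence \cite[Thm.~C.1]{hnr}. By (F1), bounded complexes with coherent cohomology are therefore represented by bounded complexes of coherent sheaves.
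\item[(F4)] If $\cT$ has finite cohomological dimension for quasi-coherent sheaves, then $\RR\Gamma(\cT,-)$ commutes with colimits on $\D_{\mathrm{qc}}(\cT)$ and sends $\D^{\le0}_{\mathrm{qc}}(\cT)$ into $\D^{\le n}$ for some $n$ \cite[Thm.~2.6]{hr-perfect}.
\end{enumerate}
A stack that is quasi-affine over a stack of finite cohomological dimension again has finite cohomological dimension. In particular, basic stacks have this property when $\bQ\subseteq k$.

\section{Vector bundles on basic stacks}\label{S:basic}

Throughout this section, $\cB$ is a basic stack. In place of the vanishing of cohomology, we use that every class of positive degree dies after tensoring with a suitable vector bundle.

\subsection{Affine neighborhoods}
We begin with Jouanolou's trick \cite{jouanolou} in the equivariant form used in \cite{totaro}.

\begin{lemma}\label{L:jouanolou}
Let $q\colon\cT\to\cB$ be a quasi-affine morphism of stacks. There are a vector bundle $V$ on $\cB$ and a surjection $\sigma\colon V_\cT\to\oh_\cT$ such that $J=\sigma^{-1}(1)\subseteq\Tot(V_\cT)$ is affine over $\cB$.
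\end{lemma}

\begin{proof}
The stack $\cT$ is open in $\overline\cT=\Spec_\cB q_*\oh_\cT$. Let $I\subseteq q_*\oh_\cT$ be a quasi-coherent ideal defining the complement. By (F1) and quasi-compactness, some coherent $\oh_\cB$-submodule of $I$ generates the unit ideal on $\cT$. Write this submodule as a quotient of a vector bundle $V$. We obtain $\sigma\colon V_{\overline\cT}\to\oh_{\overline\cT}$. The locus $\sigma^{-1}(1)$ is closed in $\Tot(V_{\overline\cT})$ and lies over $\cT$.
\end{proof}

The next lemma is a form of the Adams property of stacks with the resolution property, cf.\ \cite{schappi}.

\begin{lemma}\label{L:efface}
There is a sequence of vector bundles $\oh_\cB=\cA_0\to\cA_1\to\cdots$ such that each $\oh_\cB\to\cA_m$ is locally split and
\[
\varinjlim_m H^i(\cZ,Q\otimes\cA_m)=0
\]
for all $i>0$, all affine morphisms $\cZ\to\cB$, and all quasi-coherent sheaves $Q$ on $\cZ$.
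\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:jouanolou} to a quasi-affine morphism $\cB\to B\GL_n$. The direct image of $\oh_J$ on $\cB$ is $\varinjlim_m\Sym^mV^\vee$, where the transition maps multiply by the nowhere vanishing section $\sigma$. The regular representation of $\GL_n$ is the union of the subrepresentations
\[
C_m={\det}^{-m}\cdot k[x_{ij}]_{\le 2mn}.
\]
These are finite free $k$-modules containing $k\cdot1$ as a direct summand. Regard them as vector bundles on $\cB$ and put $\cA_m=\Sym^mV^\vee\otimes C_m$.

Then $\varinjlim\cA_m$ is the direct image of the structure sheaf of the affine scheme $J'=J\times_{B\GL_n}\Spec k$ along the affine morphism $J'\to\cB$. Cohomology commutes with filtered colimits, so the colimit in the statement is the cohomology of a quasi-coherent sheaf on the affine scheme $\cZ\times_\cB J'$.
\end{proof}

The torsor $J$ usually has smaller stabilizers than $\cT$. Enlarging its structure group restores them along any given $\cZ$.

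\begin{lemma}[Affine neighborhoods]\label{L:affine}
Let $\cT$ be a stack quasi-affine over $\cB$, let $\cZ$ be a stack affine over $\cB$, and let $g\colon\cZ\to\cT$ be a $\cB$-morphism. Then $g$ lifts to a torsor $\cT'\to\cT$ under a vector bundle such that $\cT'$ is affine over $\cB$.
\end{lemma}

\begin{proof}
The stack $J$ of Lemma~\ref{L:jouanolou} is a torsor under $K=\ker\sigma$. Let $\cT'$ be the induced torsor under $K\otimes\cA_m$. For large $m$, its class in $H^1(\cZ,g^*K\otimes\cA_m)$ vanishes, so $g$ lifts. Affineness can be checked smooth-locally on $\cB$, where $\cA_m=\oh\oplus\cA'$. There $\cT'\cong J\times_\cT\Tot(K\otimes\cA')$, which is affine over $J$.
\end{proof}

\subsection{Lifting sections of complexes}

\begin{lemma}\label{L:lift}
Let $g\colon\cZ\to\cT$ be as in Lemma~\ref{L:affine}, with $\cZ$ possibly empty. Let $C$ be a connective complex on $\cT$ with coherent cohomology, and let $s\in H^0(\cZ,\LL g^*C)$. Assume that $C$ is perfect or that $\cT$ has finite cohomological dimension. Then there are a vector bundle $P$ on $\cT$ and a morphism $P\to C$, surjective on $\cH^0$, such that $s$ is the image of a section of $g^*P$.
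\end{lemma}

\begin{proof}
\textbf{Step 1: Reduction to a bounded complex of vector bundles.}
By (F2) and (F3), a bounded connective complex with coherent cohomology is represented by a complex of vector bundles in degrees $\le0$. If $C$ is perfect, then a sufficiently low canonical truncation of this complex still consists of vector bundles and represents $C$.

Suppose instead that $\cT$ has finite cohomological dimension. So does $\cZ$, since $g$ is affine. Choose $n\ge0$ as in (F4) for both stacks, and put $m=2n+1$. Represent $\tau^{\ge-m}C$ by a complex of vector bundles in degrees $\le0$, and let $Q$ be its subcomplex of terms in degrees $\ge-n$. The obstruction to lifting $Q\to\tau^{\ge-m}C$ to $C$ lies in
\[
H^1(\cT,Q^\vee\otimes\tau^{<-m}C).
\]
This group vanishes because the coefficients lie in $\D^{\le-n-2}$. The cone of a lift $Q\to C$ lies in $\D^{\le-n-1}$. Hence $Q\to C$ is surjective on $\cH^0$, and $s$ lifts to $H^0(\cZ,g^*Q)$. We may thus replace $C$ by $Q$.

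\textbf{Step 2: Shortening the complex.}
Now $C=[C^{-n}\to\cdots\to C^0]$ is a complex of vector bundles. We use induction on $n$, the case $n=0$ being trivial. Let $n>0$. The projection $C\to C^{-n}[n]$ sends $s$ to a class in $H^n(\cZ,g^*C^{-n})$. By Lemma~\ref{L:efface}, this class dies in $H^n(\cZ,g^*C^{-n}\otimes\cA_m)$ for some $m$. Define a complex $D$ by
\[
D^{-n}=C^{-n}\otimes\cA_m,\qquad
D^{-n+1}=(D^{-n}\oplus C^{-n+1})/C^{-n},
\]
where the second term is the pushout, and by $D^i=C^i$ for $i>-n+1$. Since $C^{-n}\to D^{-n}$ is locally split, $D$ is a complex of vector bundles and $C\to D$ is a quasi-isomorphism.

The image of $s$ in $H^n(\cZ,g^*D^{-n})$ is zero. So $s$ comes from the subcomplex $[D^{-n+1}\to\cdots\to D^0]$, which maps to $D\simeq C$ surjectively on $\cH^0$. We conclude by induction.
\end{proof}

\section{Presentations of an atlas}\label{S:pres}

A stack need not carry a faithful vector bundle. As in \cite{totaro,gross}, we use instead a coherent sheaf that generates the algebra of functions on an atlas.

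\subsection{The sheaf of presentations}

\begin{setup}\label{Setup}
Let $\cX$ be a stack, let $\cB$ be a basic stack, and put $\cS=\cX\times\cB$. Choose a smooth surjection $p\colon U\to\cX$ from an affine scheme. After multiplying the components of $U$ by affine spaces, we may assume that $p$ has constant relative dimension $e$. The morphism $p$ is affine, and $U^{[2]}=U\times_\cX U$ is an affine scheme.

Put $E=p_*\oh_U$. By (F1), there is a coherent subsheaf $M\subseteq E$ that generates $E$ as an algebra. Choose $d\ge1$ such that the kernel of $\Sym M\to E$ is generated in degrees $\le d$. Let $N\subseteq E$ be the image of $\bigoplus_{j=0}^dM^{\otimes j}$.

Finally, let $V_0$ and $V_1$ be vector bundles on $\cB$, to be chosen in Section~\ref{S:main}, and put $F=\bigoplus_{j=0}^dV_0^{\otimes j}$.
\end{setup}

If $Y$ is an algebraic stack over $\cS$, then a surjection $\varphi\colon V_0\to M_Y$ of sheaves on $Y$ induces a surjection $\mu(\varphi)\colon F\to N_Y$.

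\begin{definition}
A \emph{presentation} on $Y$ is a pair $(\varphi,\psi)$, where $\varphi\colon V_0\to M_Y$ is a surjection and
\[
V_1\xrightarrow{\ \psi\ }F\xrightarrow{\ \mu(\varphi)\ }N_Y\longrightarrow0
\]
is an exact sequence on $Y$. Presentations are stable under pullback. They form an \'etale sheaf of sets $\Pres$ on the category of schemes over $\cS$.
\end{definition}

Let $\bH=\Tot(V_1^\vee\otimes F)$, a vector bundle over $\cB$. Let $\Lambda\subseteq\Spec_\bH\Sym V_0$ be the closed substack whose ideal is generated by the image of the tautological map $V_1\to F\to\Sym V_0$. Thus $\bH$ is a space of equations, and $\Lambda\to\bH$ is the universal zero locus. A presentation on $Y$ gives a $\cB$-morphism $\psi\colon Y\to\bH$.

\begin{lemma}\label{L:presentation}
A presentation on $Y$ determines an isomorphism
\[
U\times_\cX Y\cong\Lambda\times_\bH Y
\]
over $Y$, compatibly with base change.
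\end{lemma}

\begin{proof}
Let $I\subseteq\Sym V_0$ be the ideal on $Y$ generated by the image of $\psi$, that is, by the image of $\ker\mu(\varphi)$. It lies in the kernel of the surjection $\Sym V_0\to E_Y$ induced by $\varphi$. It contains $\ker\varphi$, so $(\Sym V_0)/I$ is a quotient of $\Sym M_Y$. The kernel of $\Sym M_Y\to E_Y$ is generated by the image of $\ker(\bigoplus_jM^{\otimes j}\to N)_Y$. Since $F\to\bigoplus_jM_Y^{\otimes j}$ is surjective, these generators lift locally to $\ker\mu(\varphi)$. Hence $(\Sym V_0)/I=E_Y$.
\end{proof}

\subsection{Recovering the stack from functions on presentations}
A stack $\cT$ over $\cS$ that is quasi-affine over $\cB$ is representable and separated over $\cS$. We identify it with the sheaf of sets that it represents on schemes over $\cS$.

\begin{proposition}\label{P:affinization}
Let $S$ be an affine scheme of finite type over $k$, with a morphism $S\to\cS$ and a presentation. Let $\Psi\subseteq\Pres$ be the image of $S$ as an \'etale sheaf. Then there are a stack $\cT$ over $\cS$, quasi-affine over $\cB$, and a morphism $\Psi\to\cT$ over $\cS$.
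\end{proposition}

\begin{proof}
\textbf{Step 1: The functions on $\Psi$.}
On the affine scheme $S\times_\cS S$ we have two presentations $(\varphi_1,\psi_1)$ and $(\varphi_2,\psi_2)$. On this scheme, choose an exact sequence
\[
\oh^a\xrightarrow{\ \delta\ }\oh^b\longrightarrow V_0^\vee\otimes M\longrightarrow0
\]
and a section $v$ of $\oh^b$ lifting $\varphi_1-\varphi_2$. Let $S'\subseteq(S\times_\cS S)\times\bA^a$ be the closed subscheme defined by $\psi_1=\psi_2$ and $\delta(t)=v$, where $t$ is the coordinate on $\bA^a$. Every morphism from an affine scheme to $S\times_{\Pres}S$ lifts to $S'$. Thus $\Psi$ is the coequalizer of $S'\rightrightarrows S$ in the category of sheaves.

Both $S$ and $S'$ are affine over $\bH$, and the two maps $S'\rightrightarrows S$ are $\bH$-morphisms. Let $\mathcal{R}$ be the equalizer of the two induced maps between the direct images of $\oh_S$ and $\oh_{S'}$. It is a quasi-coherent $\oh_\bH$-algebra. Put $\cT_\infty=\Spec_\bH\mathcal{R}$. The morphism $S\to\cT_\infty$ descends to a $\cB$-morphism $\alpha\colon\Psi\to\cT_\infty$.

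For an algebraic stack $Y$ over $\cT_\infty$, write $Y_S$ and $Y_{S'}$ for its base changes. By flat base change,
\begin{equation}\label{E:descent}
\Gamma(Y,\oh)=\Eq\bigl(\Gamma(Y_S,\oh)\rightrightarrows\Gamma(Y_{S'},\oh)\bigr)
\quad\text{if $Y\to\cT_\infty$ is flat.}
\end{equation}

\textbf{Step 2: Smoothness of the universal zero locus.}
Put $\Lambda_\infty=\Lambda\times_\bH\cT_\infty$. By Lemma~\ref{L:presentation}, $(\Lambda_\infty)_S=U\times_\cX S$, which is smooth over $S$ of relative dimension $e$. We claim that $\Lambda_\infty\to\cT_\infty$ is smooth at every point $\lambda$ in the image of $(\Lambda_\infty)_S$.

The claim is smooth-local on $\cB$, and \eqref{E:descent} persists after smooth base change. So we may assume that $\cB$ is an affine scheme and that $V_0$ is free of rank $r$. The fiber of $\Lambda_\infty\to\cT_\infty$ through $\lambda$ is smooth of dimension $e$, because this holds after a field extension. We can therefore choose $r-e$ equations of $\Lambda_\infty$ with independent relative differentials at $\lambda$. In an open neighborhood $O\subseteq\bA^r_{\cT_\infty}$ of $\lambda$, they cut out a scheme $Y$ that is smooth over $\cT_\infty$ of relative dimension $e$. It contains $\Lambda_\infty\cap O$ as a closed subscheme.

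The base change $(\Lambda_\infty\cap O)_S\to Y_S$ is a closed immersion of smooth $S$-schemes of the same relative dimension, so it is also open. Its characteristic function is an idempotent on $Y_S$. Both pullbacks of this idempotent to $Y_{S'}$ are the characteristic function of $(\Lambda_\infty\cap O)_{S'}$. By \eqref{E:descent}, there is an open and closed subscheme $Y'\subseteq Y$ with $Y'_S=(\Lambda_\infty\cap O)_S$. It contains $\lambda$. All equations of $\Lambda_\infty$ vanish on $Y'_S$, hence on $Y'$ by \eqref{E:descent}. Thus $Y'$ is an open neighborhood of $\lambda$ in $\Lambda_\infty$, which proves the claim.

\textbf{Step 3: The morphism to $\cX$.}
Let $\Lambda^\circ\subseteq\Lambda_\infty$ be the smooth locus over $\cT_\infty$, and let $\cT^\circ_\infty\subseteq\cT_\infty$ be its image, which is open. By Step 2, $\Lambda^\circ_S=U\times_\cX S$. In particular, $\alpha$ factors through $\cT_\infty^\circ$. We have projections
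\[
\Lambda^\circ_S\to U\qquad\text{and}\qquad
(\Lambda^\circ\times_{\cT_\infty}\Lambda^\circ)_S=U^{[2]}\times_\cX S\to U^{[2]}.
\]
The isomorphism of Lemma~\ref{L:presentation} depends only on the presentation, so the two pullbacks of each projection to $S'$ agree. The targets are affine schemes. By \eqref{E:descent}, the projections descend to morphisms
\[
\Lambda^\circ\to U\qquad\text{and}\qquad
\Lambda^\circ\times_{\cT_\infty}\Lambda^\circ\to U^{[2]}.
\]
These are compatible with source, target and composition. Indeed, each compatibility is an equality between morphisms from a fiber power of $\Lambda^\circ$ to an affine scheme, and by \eqref{E:descent} it can be checked over $S$. Descent along the smooth surjection $\Lambda^\circ\to\cT^\circ_\infty$ now gives a morphism $f\colon\cT^\circ_\infty\to[U/U^{[2]}]=\cX$.

Let $Y$ be a scheme over $\cS$ and let $\xi\in\Psi(Y)$. The pullback of the descent datum along $\alpha(\xi)$ is identified by Lemma~\ref{L:presentation} with $U\times_\cX Y$ and its projections. This can be checked \'etale-locally on $Y$, where $\xi$ comes from $S$. Hence $f\circ\alpha(\xi)$ is isomorphic to the structure morphism $Y\to\cX$, naturally in $Y$ and $\xi$. This makes $\alpha$ a morphism over $\cS$.

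\textbf{Step 4: Approximation.}
Replace $\cT_\infty^\circ$ by a quasi-compact open substack containing the image of $S$. By (F1), $\mathcal{R}$ is the filtered union of its finitely generated subalgebras $\mathcal{R}_i$. For large $i$, the open substack $\cT_\infty^\circ$ is the preimage of an open substack $\cT\subseteq\Spec_\bH\mathcal{R}_i$. Since $\cX$ is of finite presentation over $k$, the morphism $f$ factors through $\cT$ after increasing $i$ \cite[App.~B]{rydh}. The stack $\cT$ is quasi-affine over $\cB$, and $\Psi\to\cT_\infty^\circ\to\cT$ is the required morphism.
\end{proof}

\section{Derived presentations}\label{S:derived}

We keep Setup~\ref{Setup}. The kernel of $\mu(\varphi)$ does not commute with base change, since $N$ need not be flat. We therefore replace it by a homotopy fiber. All test schemes remain classical.

\subsection{Spaces of sections}
In this section and the next, a \emph{presheaf} is a presheaf of spaces on the category of affine schemes over $\cS$. Limits are homotopy limits, and products of presheaves are taken over $\cS$. A morphism of presheaves $Y'\to Y$ is \emph{formally smooth} if
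\[
Y'(R')\longrightarrow Y'(R)\times_{Y(R)}Y(R')
\]
is surjective on $\pi_0$ for every $\Spec R'\to\cS$ and every surjection $R'\to R$ with nilpotent kernel. We call it a \emph{formally smooth cover} if, in addition, $Y'(R)\to Y(R)$ is always surjective on $\pi_0$. Both classes are stable under composition and base change. Open immersions are formally smooth. A representable morphism of stacks is formally smooth if and only if it is smooth.

A connective complex $C$ on a presheaf $Y$ is a family of objects $C_y\in\D^{\le0}(R)$, for $y\in Y(R)$, coherently compatible with derived base change. On an algebraic stack, this is a connective object of $\D_{\mathrm{qc}}$. Let $\Sec(C)\to Y$ be the presheaf whose fiber over $y$ is the space $\Map_R(R,C_y)$. For a vector bundle $P$, we have $\Sec(P)=\Tot(P)$.

\begin{lemma}\label{L:sections}
Let $C'\to C$ be a morphism of connective complexes on $Y$ that is surjective on $\cH^0$. Then $\Sec(C')\to\Sec(C)$ is a formally smooth cover. In particular, $\Sec(C')\to Y$ is formally smooth.
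\end{lemma}

\begin{proof}
Surjectivity on $\pi_0$ is the hypothesis. The fiber $D$ of $C'\to C$ is connective. Let $y\in Y(R')$, and let $R'\to R$ be a surjection with kernel $I$. The fiber of
\[
C'_y\longrightarrow(C'_y\otimes^\LL_{R'} R)\times_{C_y\otimes^\LL_{R'} R}C_y
\]
is $D_y\otimes^\LL_{R'}I$, which is connective. So this map is surjective on $H^0$, as required. For the last assertion, take $C=0$.
\end{proof}

\subsection{The presheaf of derived presentations}
Let $\LL M$ and $\LL N$ be the derived pullbacks of $M$ and $N$ from $\cX$. Let
\[
\Phi_0\subseteq\Sec(V_0^\vee\otimes\LL M)
\]
be the open subpresheaf of morphisms $\tilde\varphi\colon V_0\to\LL M$ that are surjective on $\cH^0$. On $\cX$ there are morphisms $M^{\otimes^\LL j}\to M^{\otimes j}\to N$ for $j\le d$. So the universal $\tilde\varphi$ induces a morphism $F\to\LL N$ on $\Phi_0$, which is surjective on $\cH^0$. Its fiber $K$ is a connective pseudo-coherent complex on $\Phi_0$. Let
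\[
\Phi\subseteq\Sec(V_1^\vee\otimes K)
\]
be the open subpresheaf of morphisms $\tilde\psi\colon V_1\to K$ that are surjective on $\cH^0$.

By Lemma~\ref{L:sections}, \emph{$\Phi$ is formally smooth over $\cS$}. Moreover, the sequence $\cH^0(K)\to F\to N\to0$ is exact on every test scheme. We therefore obtain a morphism
\[
\Phi\longrightarrow\Pres,\qquad
(\tilde\varphi,\tilde\psi)\longmapsto\bigl(\cH^0(\tilde\varphi),\ V_1\to K\to F\bigr).
\]
If $\cX$ is regular, then $\LL M$, $\LL N$ and $K$ are perfect.

\begin{proposition}\label{P:cover}
Let $g\colon\cZ\to\cT$ be a morphism of stacks over $\cS$, where $\cT$ is quasi-affine over $\cB$ and $\cZ$ is affine over $\cB$. Let $\zeta\colon\cZ\to\Phi$ be a morphism over $\cS$. Assume that $\cT$ has finite cohomological dimension or that $\cX$ is regular. Then there are a stack $\widetilde\cT$, quasi-affine over $\cT$, and a formally smooth cover
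\[
(\pi,\beta)\colon\widetilde\cT\longrightarrow\cT\times_\cS\Phi
\]
through which $(g,\zeta)$ factors up to homotopy.
\end{proposition}

\begin{proof}
Let $\zeta_0\colon\cZ\to\Phi_0$ be the image of $\zeta$, and let $C_0$ be the complex $V_0^\vee\otimes\LL M$ on $\cT$. Then $\zeta_0$ defines a class in $H^0(\cZ,\LL g^*C_0)$. Let $P_0\to C_0$ be given by Lemma~\ref{L:lift} for this class. Let $\cT_0\subseteq\Tot(P_0)$ be the preimage of the open subpresheaf $\cT\times_\cS\Phi_0\subseteq\Sec(C_0)$. By Lemma~\ref{L:sections}, $\cT_0\to\cT\times_\cS\Phi_0$ is a formally smooth cover. By the choice of $P_0$, the morphism $(g,\zeta_0)$ lifts up to homotopy to some $g_0\colon\cZ\to\cT_0$.

Let $C_1$ be the pullback of $V_1^\vee\otimes K$ to $\cT_0$. Then $\cT_0\times_{\Phi_0}\Phi$ is open in $\Sec(C_1)$. The morphisms $g_0$ and $\zeta$, together with the chosen homotopy, give a morphism $\cZ\to\cT_0\times_{\Phi_0}\Phi$, and hence a class in $H^0(\cZ,\LL g_0^*C_1)$. Let $P_1\to C_1$ be given by Lemma~\ref{L:lift} on $\cT_0$ for this class. Let $\widetilde\cT\subseteq\Tot(P_1)$ be the preimage of $\cT_0\times_{\Phi_0}\Phi$. Both morphisms
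\[
\widetilde\cT\longrightarrow\cT_0\times_{\Phi_0}\Phi\longrightarrow\cT\times_\cS\Phi
\]
are formally smooth covers, and $(g,\zeta)$ lifts to $\widetilde\cT$ up to homotopy.
\end{proof}

\begin{corollary}\label{C:alpha}
There are a stack $\cT$ over $\cS$, quasi-affine over $\cB$, and a morphism $\alpha\colon\Phi\to\cT$ over $\cS$.
\end{corollary}

\begin{proof}
Choose a smooth surjection $S_0\to\cS$ from an affine scheme. It is affine over $\cB$, and $S_0$ has cohomological dimension zero. Apply Proposition~\ref{P:cover} to $S_0$, with $\cZ$ empty. We obtain a quasi-affine scheme of finite type that covers $S_0\times_\cS\Phi$. Let $S$ be the disjoint union of a finite affine open cover of this scheme.

Every point of $\Phi$ lifts to $S$ \'etale-locally. Hence $\Phi\to\Pres$ factors through the image $\Psi$ of $S$, and Proposition~\ref{P:affinization} applies.
\end{proof}

\section{The smooth local structure of algebraic stacks}\label{S:main}

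Let $\cX$, $\cB$ and $z\colon\cZ\to\cX$ be as in Theorem~\ref{T:factor}, and put $\cS=\cX\times\cB$. By a \emph{chart} we mean a factorization $\cZ\to\cW\to\cS$ through a stack $\cW$ that is smooth over $\cS$ and quasi-affine over $\cB$.

\subsection{Existence of charts}

\begin{proposition}\label{P:chart}
If $\cB$ has finite cohomological dimension or $\cX$ is regular, then a chart exists.
\end{proposition}

\begin{proof}
Choose $U$, $M$, $d$ and $N$ as in Setup~\ref{Setup}.

\textbf{Step 1: A derived presentation on $\cZ$.}
Apply Lemma~\ref{L:lift} to the complex $\LL z^*M$ on the stack $\cZ$, with no section to lift, and then apply (F2). We obtain a vector bundle $V_0$ on $\cB$ and a morphism $\tilde\varphi\colon(V_0)_\cZ\to\LL z^*M$ that is surjective on $\cH^0$. This is a morphism $\cZ\to\Phi_0$. In the same way, there are a vector bundle $V_1$ on $\cB$ and a morphism $\tilde\psi\colon(V_1)_\cZ\to K_\cZ$ that is surjective on $\cH^0$. With these choices of $V_0$ and $V_1$, we have a morphism $\zeta\colon\cZ\to\Phi$.

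\textbf{Step 2: The equalizer.}
Let $\alpha\colon\Phi\to\cT$ be as in Corollary~\ref{C:alpha}, and put $g=\alpha\circ\zeta$. Proposition~\ref{P:cover} gives a formally smooth cover $(\pi,\beta)\colon\widetilde\cT\to\cT\times_\cS\Phi$ and a lift $\iota\colon\cZ\to\widetilde\cT$ of $(g,\zeta)$. Define $\cW$ by the cartesian squares
\[
\xymatrix@C=16mm{
\cW\ar[r]\ar[d] & \Phi\ar[r]^{\alpha}\ar[d]^{(\alpha,\mathrm{id})} & \cT\ar[d]^{\Delta}\\
\widetilde\cT\ar[r]^-{(\pi,\beta)} & \cT\times_\cS\Phi\ar[r]^{\mathrm{id}\times\alpha} & \cT\times_\cS\cT.
}
\]
The outer rectangle shows that $\cW$ is the equalizer of the two $\cS$-morphisms $\pi,\ \alpha\circ\beta\colon\widetilde\cT\to\cT$. Since $\cT\to\cS$ is representable and separated, $\cW$ is a closed substack of $\widetilde\cT$. In particular, it is of finite type and quasi-affine over $\cB$.

The left square shows that $\cW\to\Phi$ is formally smooth. As $\Phi\to\cS$ is formally smooth, $\cW\to\cS$ is smooth. Finally, $\pi\circ\iota=g=\alpha\circ\beta\circ\iota$, so $\iota$ factors through $\cW$.
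\end{proof}

\subsection{Representability of charts}

\begin{proposition}\label{P:representable}
In the situation of Proposition~\ref{P:chart}, suppose that $z$ is quasi-affine. Then there is a chart such that $\cW\to\cX$ is representable.
\end{proposition}

\begin{proof}
Start with any chart, and let $h\colon\cW\to\cX$ be the projection. Let $V$ be the pullback of the standard representation along a quasi-affine morphism $\cB\to B\GL_n$. Since $U\times_\cX\cZ$ is a quasi-affine scheme, the pullback of $V$ to it is generated by finitely many global sections. These form an element
\[
s\in H^0(\cZ,V^{\oplus m}\otimes z^*E).
\]

The sheaf $E$ is flat, so $z^*E=\LL z^*E$ is the colimit of the complexes $\LL z^*M'$ over the coherent subsheaves $M'\subseteq E$. The functor $H^0(\cZ,V^{\oplus m}\otimes-)$ commutes with this colimit. If $\cB$ has finite cohomological dimension, this is (F4). If $\cX$ is regular, it holds because the complexes all lie in degrees $[-\dim U,0]$. Thus $s$ comes from $H^0(\cZ,V^{\oplus m}\otimes\LL z^*M')$ for some $M'$.

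Apply Lemma~\ref{L:lift} to $V^{\oplus m}\otimes\LL h^*M'$, and replace $\cW$ by the resulting $\Tot(P)$. Then $s$ extends to a section of $V^{\oplus m}\otimes h^*E$, that is, to $m$ sections of $V$ on $U\times_\cX\cW$. Let $O\subseteq U\times_\cX\cW$ be the open substack where they generate $V$. It contains the image of $U\times_\cX\cZ$.

The inertia of $O$ acts trivially on $V$, since $V$ is globally generated on $O$. It acts faithfully, since $O\to B\GL_n$ is representable. So $O$ is an algebraic space. Let $\cW^\circ\subseteq\cW$ be the image of $O$. It is open and contains the image of $\cZ$. The relative inertia of $\cW^\circ\to\cX$ pulls back to the inertia of $O$ along the smooth surjection $O\to\cW^\circ$. Hence it is trivial, and $\cW^\circ$ is the required chart.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{T:factor}]
In case (a), Proposition~\ref{P:chart} gives a chart. In case (b), choose a quasi-affine morphism $\cX\to\cX'$ to a regular stack. Proposition~\ref{P:chart} gives a chart $\cW'$ for $\cZ\to\cX'$, and then $\cW=\cW'\times_{\cX'}\cX$ is a chart for $\cZ\to\cX$. In both cases, if $z$ is quasi-affine, we may assume that $\cW\to\cX$ is representable by Proposition~\ref{P:representable}.

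By Lemma~\ref{L:affine}, after replacing $\cW$ by a torsor under a vector bundle, we may assume that $\cW$ is affine over $\cB$. By (F1) and (F2), there is a closed immersion $\cZ\to\Tot(V)$ over $\cB$ for some vector bundle $V$ on $\cB$. After replacing $\cW$ by $\cW\times_\cB\Tot(V)$, the morphism $\cZ\to\cW$ is a closed immersion. Both replacements are along smooth affine morphisms, so they preserve the other properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Replace $\cX$ by a quasi-compact open neighborhood of $x$, chosen to satisfy (R) if that is the hypothesis. In the other cases, $BG_x$ has finite cohomological dimension. The canonical morphism $z\colon BG_x\to\cX$ is an immersion, hence quasi-affine.

Apply Theorem~\ref{T:factor} with $\cZ=\cB=BG_x$. Since $\cW$ is affine over $BG_x$, we have $\cW=[\Spec A/G_x]$. The section $BG_x\to\cW$ is a fixed $k$-point $w$. The morphism $h\colon\cW\to\cX$ is representable, and it is smooth because $BG_x$ is smooth over $k$. Its composition with the section is $z$, so it induces the identity of $G_x$. Finally, $\Spec A\to\cX$ is the base change of $\cW\to\cX\times BG_x$ along $\Spec k\to BG_x$, so it is smooth.
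\end{proof}

\begin{remark}[Comparison of charts]
Let $(\Spec A,w)$ be as in Theorem~\ref{T:local}. Let $(\Spec A',w')$ be an affine $G_x$-scheme with a fixed point, carrying an equivariant deformation of $x$. Then $\Spec A\times_\cX\Spec A'$ is an affine $G_x$-scheme, smooth over $\Spec A'$, and $(w,w',\mathrm{id}_x)$ is a fixed point. So every equivariant deformation is pulled back from the chart after passing to a smooth equivariant neighborhood. In particular, any two such charts are dominated by a third.
\end{remark}

\section{Applications}\label{S:applications}

\subsection{Equivariant deformations and equivariant geometry}

\begin{proof}[Proof of Corollary~\ref{C:rim}]
The family $\Spec A\to\cX$ of Theorem~\ref{T:local} is smooth, hence versal at $w$. Its factorization through $[\Spec A/G_x]$ is an action of $G_x$ on the family, which restricts at $w$ to the tautological action on $x$. Choose a finite-dimensional subrepresentation $V$ of the maximal ideal of $w$ that generates $A$. Choose a finite-dimensional subrepresentation $V'\subseteq\Sym V$ that generates the kernel of $\Sym V\to A$. Then $\Spec A$ is the zero scheme of the induced map $V^\vee\to V'^\vee$.
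\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:sumihiro}]
The stack $\cX=[X/G]$ has affine diagonal, and it is regular if $X$ is regular. Apply Theorem~\ref{T:factor} with $\cB=BG$ and $\cZ=[Z/G]$. Let $\cW'\to\cX$ be the base change of $\cW\to\cX\times BG$ along the graph of $\cX\to BG$. This graph is affine, so $\cW'$ is affine over $\cW$ and hence over $BG$. Moreover, $\cW'\to\cX$ is a smooth morphism over $BG$ through which $\cZ$ factors. Pulling back along $\Spec k\to BG$ gives the result.
\end{proof}

\subsection{Atlases that lift all residual gerbes}

\begin{proof}[Proof of Corollary~\ref{C:atlas}]
Since $\cX$ has affine stabilizers, it has a finite stratification by locally closed substacks $\cZ_i$ that are quasi-affine over $B\GL_{n_i}$ \cite[Prop.~2.6]{hr-groups}. By (F1) and (F2), $\cZ_i$ immerses in a vector bundle over $B\GL_{n_i,k}$. It is thus closed in an open substack $\cB_i$ of this bundle, and $\cB_i$ is basic and smooth over $k$.

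Theorem~\ref{T:factor} factors the immersion $\cZ_i\to\cX$ as a closed immersion $\cZ_i\to\cW_i$ into a basic stack, followed by a smooth representable morphism. The residual gerbe of a point of $\cZ_i$ is the same in $\cZ_i$, in $\cW_i$ and in $\cX$. The stack $\cW=\coprod_i\cW_i$ has the resolution property, so it is basic.
\end{proof}

\subsection{The \'etale slice theorem}
The following result is due to Alper, Hall and Rydh \cite{ahr1,ahr2}. Only the proof is new.

\begin{corollary}\label{C:etale}
In Theorem~\ref{T:local}, if $G_x$ is linearly reductive, then we can arrange that $h$ is \'etale.
\end{corollary}

\begin{proof}
Put $\cW=[\Spec A/G_x]$, and let $\mathfrak m\subseteq A$ be the ideal of $w$. Let $\Omega$ be the fiber at $w$ of the vector bundle $\Omega_{\cW/\cX}$. Since $BG_x\to\cX$ is an immersion, the conormal sequence gives an equivariant surjection $\mathfrak m\to\mathfrak m/\mathfrak m^2\to\Omega$. Choose an equivariant section, and let $A'$ be the quotient of $A$ by the ideal generated by its image.

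By the Jacobian criterion, applied after base change to an atlas of $\cX$, the morphism $[\Spec A'/G_x]\to\cX$ is \'etale at $w$. The locus where it is not \'etale is closed, invariant and disjoint from $w$. By linear reductivity, there is an invariant function that vanishes on this locus but not at $w$. Inverting it completes the proof.
\end{proof}

\appendix
\section{Examples with additive stabilizer}\label{A:examples}

Let $k$ be algebraically closed of characteristic zero. Both stacks below are smooth with affine diagonal.

\begin{example}[No affine \'etale chart]
Let $\Ga$ act on $\bP^1$ by translations, and let $x\in\cX=[\bP^1/\Ga]$ be the fixed point. Suppose that $([\Spec A/\Ga],w)\to(\cX,x)$ is \'etale, with $w$ fixed. Then $\Spec A$ is a smooth curve. The action on the component of $w$ is non-trivial, since the generic stabilizer of $\cX$ is trivial. Orbits of unipotent groups on affine varieties are closed, so this component is a single orbit. This contradicts the existence of $w$.

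Here is a smooth chart. Let $Y$ be the affine scheme of quadruples $(u,v,a,b)$, where $u$ and $v$ are scalars and $a=a_0+a_1s$ and $b=b_0+b_1s+b_2s^2$ are polynomials, subject to
\[
a(s)\,(u+sv)+b(s)\,v=1\qquad\text{and}\qquad a_1+b_2=0.
\]
The group $\Ga$ acts by translating $s$ in the polynomials $u+sv$, $a$ and $b$. The equations are equivalent to
\[
a_0u+b_0v=1,\qquad a_1u+(a_0+b_1)v=0,\qquad a_1+b_2=0.
\]
So $Y$ is an $\bA^2$-bundle over $\bA^2\smallsetminus0$, and $[u:v]\colon Y\to\bP^1$ is smooth and equivariant. The point $(1,0,1,0)$ is fixed and lies over $x$.
\end{example}

\begin{example}[No \'etale chart by the stabilizer]
This example is from \cite[\S1]{ahr1}. Let $H\to\bA^1$ be a smooth affine group scheme with fiber $\Ga$ over the origin and $\Gm$ elsewhere, and let $\cX=BH$. An \'etale morphism of stacks induces \'etale homomorphisms of stabilizers, and no subgroup of $\Ga$ admits an \'etale homomorphism to $\Gm$. Hence there is no \'etale morphism $[Y/\Ga]\to\cX$ with $Y$ a non-empty algebraic space. Theorem~\ref{T:local} gives a smooth one, with $Y$ affine and with a fixed point over the origin.
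\end{example}

\end{document}
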